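\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\epsilon}
\renewcommand{\theenumi}{\roman{enumi}}
\swapnumbers

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem*{ThmA}{Main Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Preliminaries}[Thm]{Preliminaries}
\newtheorem*{Construction*}{Construction}

\title{Homology manifolds and the $s$-cobordism theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $s$-cobordism of ENR homology manifolds with the disjoint discs property is a product, provided its ends have dimension at least $70$. This establishes a conjecture of Bryant, Ferry, Mio and Weinberger in large dimensions. There is no hypothesis on the fundamental group or on Quinn's resolution obstruction, and the Spivak normal fibration is not required to admit a euclidean reduction.
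\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Surgery theory classifies manifolds up to $s$-cobordism, and the $s$-cobordism theorem converts this into a classification up to homeomorphism. In \cite{BFMW}, Bryant, Ferry, Mio and Weinberger developed the first half of this programme for homology manifolds, and discovered examples that admit no resolution by a topological manifold. In their announcement \cite{BFMW-bull} they conjectured that the second half carries over as well, as long as one imposes the disjoint discs property. In the resolvable case the theorems of Edwards and Quinn \cite{Daverman,Quinn-obstruction} reduce this to the case of manifolds. A non-resolvable homology manifold, however, has no charts and no handles, and the problem is recorded as open in \cite{JR} and again in \cite{LV}.

The usual way of bringing manifold techniques to bear on a homology manifold is through a degree one normal map, whose existence was asserted by Ferry and Pedersen \cite{FP}. Hebestreit, Land, Weiss and Winges \cite{HLWW} have shown that this assertion is incompatible with the main theorem of \cite{BFMW}, see also \cite{erratum}, so such maps can no longer be taken for granted.

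The purpose of this paper is to prove the conjecture in large dimensions, by an argument in which normal maps do not occur.

To state the result we fix some terminology. A \emph{homology $n$-manifold} is a compact ENR $M$ with a closed sub-ENR $\partial M$, possibly empty, such that $M\setminus\partial M$ has the local homology of $\R^n$, $\partial M$ has that of $\R^{n-1}$, and $\partial M$ is a $Z$-set. The last condition means that $\id_M$ is a limit of maps missing $\partial M$; it holds if there is a collar. We say that $M$ has the \emph{disjoint discs property} (DDP) if any two maps $D^2\to M\setminus\partial M$ can be approximated by maps with disjoint images. An \emph{$s$-cobordism} $(W;X,Y)$ between homology $n$-manifolds is a homology $(n+1)$-manifold with $\partial W=X\cup Y$ and $X\cap Y=\partial X=\partial Y$, such that the inclusions of $X$ and $Y$ are simple homotopy equivalences.

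\begin{ThmA}
Let $(W;X,Y)$ be an $s$-cobordism between homology manifolds of dimension $n\geq 70$, and suppose that $W$, $X$ and $Y$ have the DDP. Then there is a retraction $W\to X$ that restricts to a homeomorphism $Y\to X$. If $X$ is closed, then $W$ is homeomorphic to $X\times[0,1]$ relative to $X$.
\end{ThmA}

The conjecture also concerns smaller dimensions, and we do not settle those.

Since we have no isotopies of $W$ at our disposal, we leave the points of $W$ where they are and move the values of a retraction $f\colon W\to X$ instead. All our moves are instances of the following.

\begin{Construction*}
For a compact ENR $M$ and a function $u\colon M\to[0,\Lambda]$, put
\[ R=\{(w,s)\mid -1\leq s\leq u(w)\}\qquad\text{and}\qquad \Gamma=\{(w,u(w))\}\subseteq R. \]
Then $(R,\Gamma)\cong(M\times[0,1],M\times 1)$. A homotopy of maps $M\to X$, parametrised by $[0,\Lambda]$, thus gives a new map $M\cong\Gamma\to X$. If $u$ rises very slowly towards a compact set $A$, then $R$ resembles $M\cup A\times[0,\Lambda]$ locally over $X$. If $M$ is a homology manifold, then Lefschetz duality in $R$ computes the local homology of the new map.
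\end{Construction*}

The failure of $f$ to be cell-like is measured by the local homology of $(W,Y)$ over $X$. We arrange that it is carried by a family of discs in $(W,Y)$ parametrised by a $14$-dimensional manifold. The classical $s$-cobordism theorem identifies this manifold with a product $F\times[0,1]$. Using the Construction we separate discs with distant parameters, and using it once more we slide the values of $f$ along $[0,1]$, which removes the local homology. In the limit this gives a cell-like retraction. Going back and forth between the two ends then gives a homeomorphism.

The final section compares the argument with earlier work and contains two consequences. One of them, a stable $h$-cobordism theorem, applies to homology manifolds of every dimension, with or without the DDP.

\section{Proof of the main result}

Throughout this section $(W;X,Y)$ is as in the Main Theorem, and we may assume that $W$ is connected. We write $I=[0,1]$ and put
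\[ j=\lfloor (n-3)/2\rfloor,\qquad q=j-2,\qquad a=q+14,\qquad k=22. \]
Since $n\geq70$, we have
\begin{equation}\label{numbers}\tag{$\ast$}
2j+3\leq n\leq 2j+4,\qquad 2a-n\leq 21,\qquad 25\leq n-a<n/2,\qquad q\geq31.
\end{equation}
We begin with our conventions and the facts from geometric and controlled topology that we use.

\begin{Preliminaries}\label{prelim}\leavevmode
\begin{enumerate}
\item\label{p:ce} A map of compact ANRs is cell-like if and only if it is an $\eps$-homotopy equivalence over its target for every $\eps>0$ \cite{Lacher}. Such maps are closed under uniform limits and are simple homotopy equivalences \cite{Chapman,West}. Every compact ENR is the cell-like image of a compact polyhedron, namely of a mapping cylinder neighbourhood in some euclidean space \cite[Section 3]{Quinn-ends}.

\item\label{p:gp} A closed subset $A$ of an ANR $M$ is a \emph{$Z_l$-set} if all maps $D^l\to M$ can be approximated by maps missing $A$. The same then holds for maps from compact metric spaces of dimension at most $l$. A closed set which is a countable union of $Z_l$-sets is a $Z_l$-set.

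In the interior of a homology $m$-manifold, and for $d\leq m-3$, a closed set is a $Z_{m-d-1}$-set if and only if it is a $Z_2$-set of dimension at most $d$. This follows from duality and the local Hurewicz theorem. In the presence of the DDP, maps from compact metric spaces of dimension less than $m/2$ can be approximated by embeddings onto $Z_2$-sets; see \cite{Bryant}.

\item\label{p:small} To avoid long chains of estimates, we let our auxiliary objects depend on a parameter $\nu\in\mathbb N$. It is suppressed from the notation, and the objects need only exist for large $\nu$. Dimensions are bounded independently of $\nu$. A quantity is \emph{small} if it tends to $0$ as $\nu\to\infty$, and two things are \emph{close} if their distance is small.

For a space $P$ with a control map to a metric space $B$, which may also depend on $\nu$, all sizes are measured in $B$, and $P|_U$ denotes the preimage of $U\subseteq B$. A map \emph{over $B$} commutes with the control maps up to a small error. It is an \emph{equivalence} if it has a homotopy inverse over $B$ with homotopies whose tracks are small.

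A statement of the form ``every small \dots\ admits a small \dots'' is automatically uniform, as one sees by choosing a worst case for each $\nu$. Such statements are therefore equivalent to their usual $\eps$-$\delta$ versions.

\item\label{p:conn} We call $P$ \emph{locally $l$-connected} if every small map $S^i\to P$ with $0\leq i\leq l$ extends to a small disc. A map $\gamma\colon P'\to P$ over $B$ is \emph{$l$-connected} if the following holds for every finite CW pair $(K,L)$ of dimension at most $l$. Given $\alpha\colon K\to P$ and $\beta\colon L\to P'$ with $\gamma\beta=\alpha|_L$, there is an extension $\beta'\colon K\to P'$ of $\beta$ such that $\gamma\beta'$ is homotopic to $\alpha$ relative to $L$ with small tracks.

By subdivision and induction over skeleta it suffices to check this for small discs. We refer to this as the \emph{local criterion}.

A pair $(P,P_0)$ is \emph{$l$-good} if both spaces are locally $l$-connected and every point of $P$ is close to a point of $P_0$. The inclusion is then $l$-connected.

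\item\label{p:ext} Let $P$ be a locally $l$-connected ANR over $B$, and let $(K,L)$ be a compact metric pair of dimension at most $l+1$ over $B$ whose image is close to that of $P$. Then every map $L\to P$ over $B$ extends to a map $K\to P$ over $B$. To see this, extend over a neighbourhood of $L$, pass to the nerve of a fine cover, and extend over its skeleta.

\item\label{p:hur} A map $P'\to P$ over $B$, replaced by an inclusion if necessary, is \emph{acyclic in degree $i$} if for every small open $U$ there is a small open $U'\supseteq U$ such that
\[ H_i(P|_U,P'|_U)\longrightarrow H_i(P|_{U'},P'|_{U'}) \]
vanishes. The controlled Hurewicz and Whitehead theorems \cite[Section 5]{Quinn-ends} say the following. A map between locally $1$-connected spaces which is acyclic in degrees at most $l$ is $l$-connected. An $l$-connected map between compact ENRs of dimension less than $l$ is an equivalence.

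\item\label{p:bm} If $P'\to P$ is $l$-connected, then for small $U$ and suitable small $U'$ the map $(P,P')|_U\to(P,P')|_{U'}$ factors up to homotopy through a pair which is $l$-connected in the ordinary sense: adjoin the $l$-skeleton of $P|_U$ to $P'|_U$. Similarly, if $P$ is locally $l$-connected, then $P|_U\to P|_{U'}$ factors through an $l$-connected complex. For two pairs with a common subspace one can do this twice, enlarging the first pair by a pushout in the second step.

The Blakers--Massey theorem therefore takes the following form. Let $P=P_1\cup P_2$ be a union of closed ANRs meeting in an ANR, and suppose that $P_1\cap P_2\to P_i$ is $l_i$-connected. Then $P_1\to P$ is $l_2$-connected. Moreover, every small map
\[ (D^t;D^{t-1}_+,D^{t-1}_-)\longrightarrow(P;P_1,P_2),\qquad t\leq l_1+l_2, \]
can be deformed into $P_1$ with small tracks, fixing $D^{t-1}_+$ and keeping $D^{t-1}_-$ in $P_2$.

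\item\label{p:dual} Let $M$ be a homology $m$-manifold over $B$ whose boundary is the union of two homology manifolds $\partial_\pm$ along their common boundary. Suppose that preimages of small sets are orientable. In our applications either $M$ is orientable or the control map has a component $M\to X$ which is a homotopy equivalence, so this holds. For small open $U$, Lefschetz duality gives natural isomorphisms
\[ H_i(M|_U,\partial_+|_U)\cong\check H^{m-i}(M,\partial_-\cup M|_{B\setminus U}). \]
Up to enlarging $U$, the right hand side is invariant under equivalences of pairs over $B$. In particular, if $(M,\partial_-)$ is equivalent to a relative CW complex of dimension at most $d$, then $\partial_+\to M$ is acyclic in degrees less than $m-d$.

\item\label{p:handle} Finally, we use two results about compact PL triads $(V;V_0,V_1)$ of fixed dimension $N\geq6$ over a fixed compact ENR \cite[Section 6 and Theorem 2.7]{Quinn-ends}.

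The first is controlled handle trading. If $V_i\to V$ is $l_i$-connected, where $l_i\geq2$ and $l_0+l_1\leq N-3$, then $V$ has a decomposition on $V_0$ into small handles whose indices lie between $l_0+1$ and $N-l_1-1$.

The second is the thin $h$-cobordism theorem. If the control map is $2$-connected and both maps $V_i\to V$ are equivalences, then $V\cong V_0\times I$ relative to $V_0$, in such a way that the arcs $x\times I$ are small.
\end{enumerate}
\end{Preliminaries}

\subsubsection*{Carriers}
We have to deal with polyhedra in $W$ slightly above the middle dimension. We do not embed them. Instead we enlarge their images to sets of the correct homotopy type.

\begin{Lemma}\label{gp}
Let $(P,P_0)$ be a compact polyhedral pair with $\dim P\leq a$ and $\dim P_0\leq a-1$. Every map $(P,P_0)\to(W,Y)$ can be approximated by a map $g$ with the following properties:
\begin{enumerate}
\item $g^{-1}(\partial W)=P_0$ and $g(P)\cap X=\emptyset$;
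\item $g(P)\subseteq W$ and $g(P_0)\subseteq Y$ are $Z_{n-a}$-sets;
\item $g$ has no triple points, and its double points form a countable union of compact subsets of $W$ of dimension at most $20$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We apply Baire's theorem, first to maps $P_0\to Y$ and then to their extensions over $P$. Property (i) is generic because boundaries are $Z$-sets. It remains to consider compact subpolyhedra of dimension at most $d$ mapping to the interior of a homology $m$-manifold, where $(d,m)$ is $(a-1,n)$ or $(a,n+1)$. In both cases $m-d-1=n-a$ and $2d-m\leq20$.

By \eqref{p:gp} there is a countable dense family of embedded $(n-a)$-discs which are $Z_d$-sets. A generic $g$ misses them all. This gives (ii) and shows that the images under consideration have dimension at most $d$.

Now let $P_1,P_2,P_3$ be disjoint subpolyhedra. Write $g(P_1)$ as the union of a $\sigma$-compact set of dimension at most $n-a$ and a set of dimension at most $2d-m$. The former is a countable union of $Z_d$-sets, so we can move $g|_{P_2}$ off it. Then $g(P_1)\cap g(P_2)$ has dimension at most $20$. It is therefore itself a $Z_d$-set, and we can move $g|_{P_3}$ off it. Both conclusions are $G_\delta$-conditions on $g$, and countably many triples suffice for (iii).
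\end{proof}

Let $M$ be a compact ENR over $B$ and $g\colon P\to M$ a map from a compact polyhedron. A compact set $A\supseteq g(P)$ is a \emph{carrier} of $g$ if every neighbourhood $N$ of $A$ contains a neighbourhood $N'$ with the following property. For every finite CW pair $(K,L)$ of dimension at most $n+4$, and all $\alpha\colon K\to N'$ and $\beta\colon L\to P$ with $g\beta=\alpha|_L$, there is an extension $\beta'\colon K\to P$ of $\beta$ and a homotopy $\alpha\simeq g\beta'$ in $N$, relative to $L$ and with small tracks. For example, the image of an embedding is a carrier.

\begin{Lemma}\label{carrier}
Let $(P,P_0)$ be as in Lemma~\ref{gp} and let $g\colon(P,P_0)\to(W,Y)$ be a map over $B$. Suppose that all four spaces are locally $k$-connected. After an arbitrarily small change of $g$, there is a carrier $A\subseteq W\setminus X$ of $g$ such that $A\cap Y$ is a carrier of $g|_{P_0}$ in $Y$, and both are $Z_{n-a}$-sets.
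\end{Lemma}

\begin{proof}
Choose $g$ as in Lemma~\ref{gp}. We attach a disc along a loop through each double point.

Let $\Delta$ be the space of unordered pairs $\{x,x'\}$ of distinct points with $g(x)=g(x')$, and let $\Delta_0\subseteq\Delta$ be the closed subspace of pairs in $P_0$. Then $\Delta$ is locally compact of dimension at most $20$, and a pair tends to infinity precisely when $d(x,x')\to0$. Let $J\to\Delta$ be the interval bundle associated with the double cover by ordered pairs, and let $J_0$ be its restriction to $\Delta_0$.

The tautological map $\partial J\to P$ extends to a map $\omega\colon(J,J_0)\to(P,P_0)$ such that the images of the fibres are small in $B$ and have diameters in $P$ tending to $0$ at infinity. Near infinity this holds because $P_0$ and $P$ are compact ANRs. Over the remaining compact set it follows from \eqref{p:ext}, applied first to $P_0$ and then to $P$.

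In the same way we obtain a map
\[ G\colon(J\times I,J_0\times I)\longrightarrow(W,Y) \]
which equals $g\omega$ on $J\times0$ and sends the other three sides of the square over $\{x,x'\}$ to the point $g(x)$. The images of the squares are small in $B$, and their diameters in $W$ tend to $0$ at infinity.

The union of the open squares has dimension at most $22$. By \eqref{numbers}, \eqref{p:gp} and Baire's theorem, we may assume that $G$ is injective on this union, misses $g(P)$ there, and takes its compact subsets to $Z_2$-sets. We may also assume that the open squares over $\Delta_0$ go to $Y\setminus\partial Y$ and the others to $W\setminus\partial W$. Put $A=g(P)\cup G(J\times I)$. This set is compact, and by \eqref{p:gp} both $A\subseteq W$ and $A\cap Y=g(P_0)\cup G(J_0\times I)\subseteq Y$ are $Z_{n-a}$-sets.

To see that $A$ is a carrier, consider the compact space
\[ \widetilde P=\big(P\times\{\infty\}\big)\cup\{(\omega(t),(t,s))\}\subseteq P\times(J\times(0,1])^+, \]
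where $+$ denotes the one-point compactification. Shrinking $s$ gives a strong deformation retraction of $\widetilde P$ onto $P$, ending in the projection $\rho$. The maps $g$ and $G$ combine to a surjection $\tilde g\colon\widetilde P\to A$, and the deformation gives a homotopy $\tilde g\simeq g\rho$ in $A$, relative to $P$ and with small tracks.

Embed $\widetilde P$ in the Hilbert cube. Given $N$, extend $\tilde g$, $\rho$ and this homotopy over a neighbourhood $O$ of $\widetilde P$, so that the homotopy lies in the interior of $N$ and still has small tracks. The point inverses of $\widetilde P\to A$ are points or arcs, so they have arbitrarily small contractible neighbourhoods in $O$. The usual induction over the skeleta of a fine subdivision \cite{Lacher} now shows the following: if $N'$ is a sufficiently small neighbourhood of $A$, then every $\alpha\colon K\to N'$ has a lift $\tilde\alpha\colon K\to O$ extending $\beta$, up to any prescribed error in $W$. We take $\beta'=\rho\tilde\alpha$. The argument in $Y$ is the same.
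\end{proof}

Next we make the Construction precise. If $M$ is a space over $B$ by means of $e$, we view $R$ and $\Gamma$ as spaces over $B\times[0,\Lambda]$ by means of $(e(w),\max(s,0))$. We call the second coordinate the \emph{height}.

\begin{Lemma}\label{drag}
Let $M$ be a compact ENR of dimension at most $n+1$ over $B$. Let $A$ be a carrier of $g\colon P\to M$, where $\dim P\leq n$, and suppose that $A$ is a $Z_l$-set. Let a closed neighbourhood $N_0$ of $A$ and $\Lambda>0$ be given, both possibly depending on $\nu$. Then there is a function $u\colon M\to[0,\Lambda]$, equal to $\Lambda$ on $A$ and to $0$ off $N_0$, such that over $B\times[0,\Lambda]$
\begin{enumerate}
\item the inclusion $\Gamma\to R$ is $l$-connected, and
\item the map $R'=M\times[-1,0]\cup_gP\times[0,\Lambda]\to R$ is an equivalence.
\end{enumerate}
If the hypotheses also hold for a closed sub-ENR $M_0$, the set $A\cap M_0$ and a restriction $P_0\to M_0$ of $g$, then the same $u$ can be used for $M_0$.
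\end{Lemma}

\begin{proof}
Choose $r$ so that $\delta=\Lambda/r$ is small. We successively choose closed neighbourhoods $N_0\supseteq N_1\supseteq\dots\supseteq N_r$ of $A$, each in the interior of its predecessor, with two properties.
\begin{itemize}
\item[(a)] The set $N_{i+1}$ can serve as $N'$ for $N=N_i$ in the definition of a carrier.
\item[(b)] Every map $(D^t,S^{t-1})\to(M,M\setminus N_i)$ with $t\leq l$ is homotopic relative to $S^{t-1}$ to a map missing $N_{i+1}$. The tracks have diameter less than $\delta$ in $B$, and a track meeting $N_h$ with $1\leq h\leq i$ lies in $N_{h-1}$.
\end{itemize}
To arrange (b), factor $\id_M$ approximately through a finely triangulated finite complex, and move the image of its $l$-skeleton off $A$. Choose $N_{i+1}$ disjoint from this compact image and from a neighbourhood of $M\setminus\operatorname{int}N_i$. Any $t$-disc can be approximated by one factoring through the skeleton. The short homotopy on its boundary avoids $N_{i+1}$ and can be inserted as a collar. Both (a) and (b) persist when $N_{i+1}$ is shrunk, so we can arrange them for $M_0$ at the same time.

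Let $u$ be $0$ off $N_0$ and $\Lambda$ on $N_r$, with $i\delta\leq u\leq(i+1)\delta$ on $N_i\setminus N_{i+1}$. Put $N_i=M$ for $i<0$ and $N_i=\emptyset$ for $i>r$. We verify the local criterion. For a small disc in $R$, choose integers $h<i$ with $(i-h)\delta$ small, such that its heights lie strictly between $h\delta$ and $i\delta$. Its projection to $M$ then lies in $N_h$.

For (i), the boundary of the disc lies in $\Gamma$, so its projection misses $N_i$. If $i<r$, use (b) to move the projection off $N_{i+1}$ within $N_{h-1}$, replacing the second coordinate $s$ by $\min(s,u)$ along the way. In any case $u$ is now between $(h-1)\delta$ and $(i+1)\delta$ on the projection, and we raise the disc vertically to $\Gamma$.

For (ii), suppose first that $h\leq1$. Then all heights are small, and we push the disc and the given lift of its boundary vertically into $M\times[-1,0]$. If $h>1$, we push them down to height $(h-1)\delta$ and apply (a) in $N_{h-1}\times\{(h-1)\delta\}\subseteq R$. Thus $R'\to R$ is $(n+4)$-connected, and hence an equivalence by \eqref{p:hur}.
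\end{proof}

When $(M,M_0)=(W,Y)$, we write $R_Y$, $R'_Y$ and $\Gamma_Y$ for the spaces belonging to $Y$, and we always choose $N_0$ disjoint from $X$. Then $R$ is a homology $(n+2)$-manifold whose boundary is the union of
\[ \partial_+R=\Gamma\cup R_Y\qquad\text{and}\qquad\partial_-R=W\times\{-1\}\cup X\times[-1,0]. \]

\subsubsection*{A family of discs}
Fix a map $c\colon X\to C$ which is either the map to a point or a cell-like map to a compact ENR. A retraction $f\colon W\to X$ is \emph{$\eps$-thin over $C$} if $W$ admits strong deformation retractions onto $X$ and onto $Y$ whose tracks have diameter less than $\eps$ when measured by $cf$. If $C$ is a point, every retraction is $\eps$-thin. Our goal is the following gain of control.

\begin{Thm}\label{gain}
For every $\eps'>0$ there is an $\eps>0$ with the following property. For every retraction $f$ which is $\eps$-thin over $C$ and every $\delta>0$, there is a retraction $f'$ which is $\delta$-thin over $X$ and satisfies $d(cf',cf)<\eps'$.
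\end{Thm}

Let such an $f$ be given. We call a quantity \emph{$C$-small} if, measured in $C$ and for large $\nu$, it is bounded by a function of $\eps$ which tends to $0$ with $\eps$ and does not depend on $f$.

\begin{Prop}\label{uv}
After a $C$-small homotopy of $f$ relative to $X$, depending on $\nu$, the pairs $(W,X)$ and $(W,Y)$ are $j$-good over $X$.
\end{Prop}

\begin{proof}
Let $M$ be $Y$ or $W$. We show that $f|_M$ can be changed by a $C$-small homotopy relative to $\partial M$ so that $M\to X$ becomes $(j+1)$-connected. Doing this for $Y$, extending the homotopy over $W$ relative to $X$, and then doing it for $W$ proves the claim.

Let $Q$ be the Hilbert cube. There is a homeomorphism $\theta\colon M\times Q\times I\to X\times Q$ such that $\pr\circ\theta$ is homotopic to $f\circ\pr$ with $C$-small tracks. If $C$ is a point, this holds because $f|_M$ is a simple homotopy equivalence \cite{Chapman}. Otherwise we use Ferry's theorem that a sufficiently well controlled homotopy equivalence to a compact $Q$-manifold is close to a homeomorphism \cite{Ferry}. It applies to the products of $cf|_M$ and of $c$ with $Q$. We compose the first homeomorphism with the inverse of the second, identify $Q\times I$ with $Q$, and use that $c$ is cell-like to obtain the homotopy.

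By controlled $Z$-set unknotting \cite{Chapman} we may assume that $H=\pr\circ\theta$ equals $f\circ\pr$ on $M\times Q\times0$. Then $H$ descends to a cell-like map $Z\to X$, where $Z$ is the mapping cylinder of $M\times Q\to M$.

Since $M\times Q$ is the product of a polyhedron with $Q$, there is a finite complex $K$ of dimension $j+1$ with a map to $M\times Q$ which is $(j+1)$-connected over $M\times Q$. By \eqref{p:gp} and \eqref{numbers} we may assume that its first component embeds $K$ in $M\setminus\partial M$ as a $Z_{j+1}$-set. Extend its second component to a map $\kappa\colon M\to Q$, and put $\Phi(w,s)=H(w,\kappa(w),s)$. By the local criterion the map $M\cup K\times I\to Z$ is $(j+1)$-connected over $Z$. Hence $\Phi\colon M\cup K\times I\to X$ is $(j+1)$-connected over $X$.

Now apply Lemma~\ref{drag} with $A=P=K$, $l=j+1$ and $B=M$. We choose $N_0$ disjoint from $\partial M$, and we scale the metric of $B$ and choose $\Lambda$ so large that $(w,s)\mapsto\Phi(w,s/\Lambda)$ takes small sets to small sets. The map $w\mapsto\Phi(w,u(w)/\Lambda)$ is as required.
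\end{proof}

From now on $f$ is as in Proposition~\ref{uv}. For a pair $(T,T_0)$ we abbreviate
\[ \Sigma^q(T,T_0)=(T\times D^q,\;T_0\times D^q\cup T\times S^{q-1}). \]

\begin{Prop}\label{model}
There is a compact smooth codimension $0$ submanifold $F\subseteq\R^{13}$ with the following property. Put $T=F\times I$ and $(P,P_0)=\Sigma^q(T,F\times0)$. Then there are a map $p\colon T\to X$ and a map $g\colon(P,P_0)\to(W,Y)$ over $X$ such that
\begin{enumerate}
\item the induced map $Y\cup_{P_0}P\to W$ is an equivalence over $X$, and
\item the arcs $p(x\times I)$ are $C$-small.
\end{enumerate}
\end{Prop}

\begin{proof}
We first find a cell structure concentrated in four degrees. By \eqref{p:ce} and a mapping cylinder construction, $(W,Y)$ is equivalent over $X$ to a polyhedral pair, by a map which is a simple homotopy equivalence on both spaces. Let $(V,V_0)$ be a regular neighbourhood of this pair in $(\R^N_+,\R^{N-1})$ for some large fixed $N$, and let $V_1$ be the closure of $\partial V\setminus V_0$.

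The map $V_0\to V$ is $j$-connected. So is $X\to W$, and $n+1-j\leq j+5$. Applying \eqref{p:dual} first in $W$ and then in $V$, we find that $V_1\to V$ is acyclic in degrees at most $N-j-5$. It is $2$-connected by general position, and hence $(N-j-5)$-connected by \eqref{p:hur}. Handle trading now replaces $(W,Y)$ by a pair $(W',Y')$, where $Y'=V_0$ and $W'$ is obtained from $Y'$ by attaching finitely many small cells of dimensions $j+1,\dots,j+4$, that is, $q+3,\dots,q+6$. Let $W_i$ be the union of $Y'$ and the cells of dimension at most $q+i$.

Next we desuspend these cells. Let $T_2$ be the $6$-skeleton of a fine triangulation of $Y'$. It is locally $5$-connected. We construct polyhedra $T_2\subseteq\dots\subseteq T_6$ over $X$ and compatible maps over $X$
\[ g_i\colon\Sigma^q(T_i,T_2)\longrightarrow(W_i,Y'), \]
starting with the projection $g_2$. The space $T_i$ will have one new small $i$-cell $e$ for each $(q+i)$-cell $e'$ of $W'\setminus Y'$, and $g_i$ will map $e\times D^q$ to $W_{i-1}\cup e'$ with degree one on $e'$.

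Suppose that $g_i$ has been constructed, with $i\leq5$, and let $e'$ be a cell of dimension $q+i+1$. Start with the cells met by its attaching map. Adjoin all cells met by their attaching maps in $W_i$, by those of their partners in $T_i$, or by the images of these partners under $g_i$, and repeat. The dimension drops at each step, so we obtain a small collection of cells. It defines subcomplexes $E'\subseteq W_i/Y'$ and $E\subseteq T_i/T_2$, and $g_i$ induces a homology isomorphism, hence a stable equivalence, $\Sigma^qE\to E'$. The attaching map of $e'$ thus gives an element of
\[ \pi^s_{q+i}(E')\cong\pi_i^s(E). \]
As $E$ is $2$-connected and $i\leq5$, this element desuspends to $\pi_i(E)$. By \eqref{p:bm} we may treat the part of $T_2$ to which the cells are attached as $5$-connected. The element therefore lifts to a small sphere $\alpha\colon S^i\to T_i$ based in $T_2$.

The resulting family $g_i\circ(\alpha\times\id)$ of $q$-discs defines a small element of $\pi_{q+i}(W_i,Y')$. It has the same image in $\pi^s_{q+i}(E')$ as the attaching map of $e'$. By \eqref{p:bm} we may treat the relevant part of $Y'$ as $j$-connected, and we are in the stable range since $q+i\leq j+3$. So the two elements are homotopic by a small homotopy, and the sphere traced out in $Y'$ by the base points of the discs bounds a small disc. After attaching a cell along $\alpha$ we can therefore extend $g_i$ as required.

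The cellular chain complex of $(T_6,T_2)$ is now a shift of that of $(W',Y')$. This holds both as a complex with small differentials over $X$ and as a based complex over $\Z\pi_1(X)$, since small loops are null-homotopic. By \eqref{p:hur}, attaching $T_6\times D^q$ to $Y'$ along $g_6$ gives a space equivalent to $W'$ over $X$. Moreover, $T_2\to T_6$ is a simple homotopy equivalence.

Finally, let $(T,F)$ be a regular neighbourhood of $(T_6,T_2)$ in $(\R^{14}_+,\R^{13})$, and let $F'$ be the closure of $\partial T\setminus F$. We define $p$ and $g$ by composing with the collapse $(T,F)\to(T_6,T_2)$, which is cell-like on both spaces. Then (i) holds, and $F'\to T$ is $2$-connected by general position.

If $C$ is a point, the classical $s$-cobordism theorem gives $T\cong F\times I$. Otherwise $c$ is cell-like, so the control maps of $F$, $F'$ and $T$ to $C$ are $2$-connected. By (i) and the thinness of $f$, the inclusion $F\to T$ is acyclic with $C$-small control. By \eqref{p:hur} and \eqref{p:dual} in their $\eps$-$\delta$ form over $C$, both $F\to T$ and $F'\to T$ are then homotopy equivalences with $C$-small tracks. The thin $h$-cobordism theorem gives $T\cong F\times I$ satisfying (ii). Being a regular neighbourhood, $F$ is homeomorphic to a smooth submanifold of $\R^{13}$.
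\end{proof}

\subsubsection*{Separating the discs}
The next result extends prescribed functions on $T$ approximately over $W$. When these functions embed $T$, discs with distant parameters become disjoint.

\begin{Prop}\label{separate}
Let $\varphi=(\varphi_1,\dots,\varphi_{14})\colon T\to[0,\Lambda]^{14}$ be any map, where $\varphi$ and $\Lambda$ may depend on $\nu$, and put $B_i=X\times[0,\Lambda]^i$. For $0\leq i\leq14$ there are maps $e_i\colon W\to B_i$ and $g_i\colon(P,P_0)\to(W,Y)$ such that
\begin{enumerate}
\item the first component of $e_i$ is $f$, and $(W,Y)$ is $k$-good over $B_i$;
\item $e_ig_i$ is close to $(p,\varphi_1,\dots,\varphi_i)$;
\item $g_i$ is homotopic to $g$ as a map of pairs, with small tracks over $X$.
\end{enumerate}
\end{Prop}

\begin{proof}
Take $e_0=f$ and $g_0=g$, and suppose that $e_i$ and $g_i$ are given.

We first enlarge $(P,P_0)$ to make it $k$-good over $B_i$. Let $S$ be the $(k+1)$-skeleton of a finely triangulated polyhedron with a cell-like map to $Y$. It is locally $k$-connected over $B_i$. Choose a base point $\ast\in S^{q-1}$, and factor $g_i|_{T\times\ast}$ through a PL map $T\to S$, up to a small homotopy. Attaching the mapping cylinder of this map to both $P$ and $P_0$ gives a pair $(\widehat P,\widehat P_0)$ over which $g_i$ extends. The space $\widehat P$ deformation retracts onto $S$ with small tracks, and $\widehat P_0$ is obtained from the mapping cylinder by attaching small cells of dimension at least $q-1$. So the new pair is $k$-good.

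Apply Lemma~\ref{carrier} to it, and then Lemma~\ref{drag} with $l=n-a$. Put $e_{i+1}=(e_i,u)$, so that $(W,Y)$ is identified with $(\Gamma,\Gamma_Y)$ over $B_{i+1}$. The pair $(R',R'_Y)$ is $k$-good, since a small sphere either lies in the cylinder part or can be pushed down to height $0$. Hence $(R,R_Y)$ is $k$-good, and so is $(\Gamma,\Gamma_Y)$ because $n-a>k$. This proves (i).

Since $u=\Lambda$ on $g_i(P)$, we have a map
\[ \psi=(g_i,\varphi_{i+1})\colon(P,P_0)\longrightarrow(R,R_Y). \]
It remains to deform $\psi$ into $(\Gamma,\Gamma_Y)$ with small tracks over $B_{i+1}$. The projection of the result to $W$ is then $g_{i+1}$.

The pair $(R,\partial_-R)$ is equivalent to $(W\cup S\times[0,\Lambda],W)$, which has relative dimension $k+2$. By \eqref{p:dual}, the map $\Gamma\cup R_Y\to R$ is acyclic in degrees less than $n-k$. Both spaces are locally $1$-connected and $a<n-k$, so this map is $a$-connected. Furthermore, $\Gamma_Y\to\Gamma$ is $k$-connected, $\Gamma_Y\to R_Y$ is $(n-a)$-connected, and $a\leq k+(n-a)$ by \eqref{numbers}. By \eqref{p:bm}, every small map
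\begin{equation}\label{triad}\tag{$\ast\ast$}
(D^t;D^{t-1}_+,D^{t-1}_-)\longrightarrow(R;\Gamma,R_Y),\qquad t\leq a,
\end{equation}
can therefore be deformed into $\Gamma$ with small tracks, fixing $D_+^{t-1}$ and keeping $D_-^{t-1}$ in $R_Y$.

Now contract the discs over $F\times0$ to their base points inside $R_Y$, and deform $T\times\ast$ into $\Gamma_Y$, using $14\leq n-a$. Then proceed over the skeleta of a fine triangulation of $T$. For a simplex $\sigma$ not contained in $F\times0$, the cell $\sigma\times D^q$ is a map of the form \eqref{triad}, in which $D^{t-1}_+$ parametrises $\partial\sigma\times D^q\cup\sigma\times\ast$ and $D^{t-1}_-$ parametrises $\sigma\times S^{q-1}$. After fifteen such steps the deformation is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gain}]
Take $f$ as in Proposition~\ref{uv} and $T$, $p$, $g$ as in Proposition~\ref{model}. Consider the homotopy
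\[ h_s(x,t)=(x,\max(t,s)),\qquad s\in I, \]
of $T=F\times I$, and use the same symbol for its product with $D^q$. The maps $h\colon P\times I\to P$ and $h\colon P_0\times I\to P$ are both cell-like, since their point inverses are points or arcs.

Let $\varphi$ be the inclusion $T\subseteq\R^{14}$ followed by a similarity into a cube $[0,\Lambda]^{14}$. We choose the scale so large that the following hold.
\begin{itemize}
\item The set $\varphi(T)$ and its faces are nearly flat at unit scale. In particular, $P$ and $P_0$ are locally $k$-connected over $B_{14}$.
\item The unit neighbourhood of $\varphi(T)$ has a retraction $\rho$ onto $T$ such that $(y,s)\mapsto ph_{s/\Lambda}\rho(y)$ takes sets of diameter at most $1$ to small sets.
\end{itemize}
Apply Proposition~\ref{separate}, write $e_{14}=(f,e')$, and replace $g$ by $g_{14}$. The map $Y\cup_{P_0}P\to W$ is still an equivalence over $X$.

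By Lemma~\ref{carrier} we may assume that $g$ has a carrier $A$ over $B_{14}$. On a sufficiently small neighbourhood $N_0$ of $A$, the map $p\rho e'$ is defined and close to $f$. As $X$ is an ANR, there is a homotopy $\Phi\colon N_0\times[0,\Lambda]\to X$ which starts at $f$ and is close to $(w,s)\mapsto ph_{s/\Lambda}\rho e'(w)$.

Choose $u$ by Lemma~\ref{drag} with $l=n-a$. Together with $f$ on $W\times[-1,0]$, the homotopy $\Phi$ defines a map $\Phi\colon R\to X$. We put
\[ f'(w)=\Phi(w,u(w)). \]
This is a retraction, and its distance from $f$ is $C$-small by Proposition~\ref{model}(ii). Hence $d(cf',cf)<\eps'$, also for the original $f$, if $\eps$ was chosen small enough.

The map $\Phi$ takes sets which are small over $B_{14}\times[0,\Lambda]$ to small sets. So the conclusions of Lemma~\ref{drag} hold over $X$ by means of $\Phi$, and from now on we work over $X$. On $P\times[0,\Lambda]$ the control map is close to $ph$. Since $h$ is cell-like on both $P\times I$ and $P_0\times I$, it induces compatible equivalences
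\[ R\simeq R'\longrightarrow W\qquad\text{and}\qquad R_Y\simeq R'_Y\longrightarrow Y\cup_{P_0}P, \]
where the targets are controlled by $f$.

This has three consequences. First, $R_Y\to R$ is an equivalence. Second, $\partial_-R\to R$ is an equivalence, so $\Gamma\cup R_Y\to R$ is acyclic in all degrees by \eqref{p:dual}. Third, $R$ and $R_Y$ are locally $1$-connected, and hence so are $\Gamma$ and $\Gamma_Y$.

By the first two consequences, excision and the exact sequence of the triple $(R,\Gamma\cup R_Y,R_Y)$, the map $\Gamma_Y\to\Gamma$ is acyclic in all degrees. By the third and \eqref{p:hur} it is an equivalence. In other words, $Y\to W$ is an equivalence over $X$ by means of $f'$. By \eqref{p:dual} and \eqref{p:hur} the same is true of $X\to W$. Thus $f'$ is $\delta$-thin over $X$ for large $\nu$.
\end{proof}

\subsubsection*{Passage to the limit}
Call a retraction of $W$ onto one of its ends \emph{admissible} if both it and its restriction to the other end are cell-like.

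\begin{Cor}\label{admissible}
There is an admissible retraction $r\colon W\to X$. Given an admissible retraction $s\colon W\to Y$ and $\eps>0$, we can choose $r$ so that $d(sr,s)<\eps$.
\end{Cor}

\begin{proof}
Apply Theorem~\ref{gain} repeatedly with $c=\id_X$ and a summable sequence of values of $\eps'$. At each step, take for $\delta$ the thinness required by the next step. Starting from a sufficiently thin retraction over $X$, we obtain a uniformly convergent sequence whose limit is as close to the first term as we like. The limit is admissible by \eqref{p:ce}.

For the first claim, obtain the first term from Theorem~\ref{gain} with $C$ a point. For the second, take $C=Y$ and $c=s|_X$. Since $s$ and $s|_X$ are cell-like, $W$ deformation retracts onto either end with arbitrarily small tracks over $Y$. So there are arbitrarily thin retractions $f\colon W\to X$ with $sf$ arbitrarily close to $s$, and Theorem~\ref{gain} again supplies the first term.
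\end{proof}

\begin{proof}[Proof of the Main Theorem]
The hypotheses are symmetric in $X$ and $Y$. Corollary~\ref{admissible} therefore lets us choose, in alternation, admissible retractions $r_i\colon W\to X$ and $s_i\colon W\to Y$ with
\[ d(r_is_i,r_i)<\eps_i\qquad\text{and}\qquad d(s_ir_{i+1},s_i)<\eps'_i. \]
We choose $\eps_i,\eps'_i\leq2^{-i}$ successively, so that $r_i$ takes $\eps'_i$-close points to $\eps_i$-close points, and $s_i$ takes $\eps_{i+1}$-close points to $\eps'_i$-close points. Since $r_ir_{i+1}=r_{i+1}$, consecutive maps in the list
\[ r_{i+1},\qquad r_is_ir_{i+1},\qquad r_is_i,\qquad r_i \]
are $\eps_i$-close. Hence $d(r_{i+1},r_i)\leq3\eps_i$, and in the same way $d(s_{i+1},s_i)\leq3\eps'_i$. The two sequences thus converge to admissible retractions $r$ and $s$ with $rs=r$ and $sr=s$. So $r|_Y$ and $s|_X$ are inverse homeomorphisms, which proves the first claim.

Now let $X$ be closed, and let $V$ be the mapping cylinder of $r\colon W\to X$. Since $r$ is a homeomorphism on both ends, the mapping cylinder $X'$ of $r|_{\partial W}$ is homeomorphic to $X\times I$ relative to the copy of $X$ in $\partial W$. As $r$ is cell-like, the base of $V$ is a $Z$-set. It follows that $V$ is a homology manifold with boundary $X'\cup W$ and interior $(W\setminus\partial W)\times(0,1)$.

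The spaces $V$, $X'$ and $W$ have the DDP, and all three map to $X$ by compatible cell-like maps. So $(V;X',W)$ is an $s$-cobordism to which the first claim applies, in dimension $n+1$. It gives a homeomorphism $W\to X'$ which is the identity on $\partial W$.
\end{proof}

\section{Consequences and addenda}

\subsubsection*{Relation to the literature}
\begin{enumerate}
\item The proof uses neither \cite{BFMW} nor \cite{FP}, and is thus unaffected by the incompatibility found in \cite{HLWW}. It concerns uniqueness only, and does not decide which Poincar\'e complexes are realised by homology manifolds. It does apply to any realisation with the DDP of the complexes of \cite{HLWW} in our range of dimensions.

\item Proposition~\ref{uv} is a version of a theorem of Bestvina and Walsh, which Bryant, Ferry and Mio \cite{BFM} extended to homology manifolds. The idea of changing a map near a tame polyhedron comes from there. We included a proof because it is a short application of Lemma~\ref{drag}.

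\item Lemma~\ref{carrier} adapts Stallings' method of embedding a complex up to homotopy by filling in its double point loops. Bryant and Mio \cite{BM} proved an embedding theorem for PL manifolds in homology manifolds in the metastable range. Proposition~\ref{separate} plays the role of a relative version of this, with duality in $R$ replacing the piping of intersections to the boundary.

\item Bryant and Ferry have announced an $\alpha$-approximation theorem for homology manifolds with the DDP, which would imply Corollary~\ref{ce} below. That result starts from a controlled homotopy equivalence, whereas the Main Theorem assumes no control. We have not used it.

\item The number $70$ comes from \eqref{numbers}, and we have not tried to optimise it. The argument does, however, need room to separate the discs of Lemma~\ref{carrier} from a polyhedron above the middle dimension. As it stands it cannot reach the lowest dimensions of the conjecture.
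\end{enumerate}

\subsubsection*{A stable $h$-cobordism theorem}
An $h$-cobordism is defined like an $s$-cobordism, with the word ``simple'' omitted.

\begin{Cor}
Let $(W;X,Y)$ be an $h$-cobordism between closed homology manifolds of any dimension $n$. If $m\geq2$ and $n+m\geq70$, then $W\times(S^1)^m$ is homeomorphic to $X\times(S^1)^m\times I$. In particular, $X\times(S^1)^m\cong Y\times(S^1)^m$.
\end{Cor}

\begin{proof}
The product of a homology manifold with $\R^2$ has the DDP by a theorem of Daverman \cite{Daverman}, and the DDP is a local property. The Whitehead torsion vanishes by the product formula. So the Main Theorem applies.
\end{proof}

\subsubsection*{Cell-like maps}
The limit argument also gives the analogue of Edwards' approximation theorem.

\begin{Cor}\label{ce}
A cell-like map $Y\to X$ between closed homology manifolds of dimension $n\geq70$ with the DDP is a uniform limit of homeomorphisms.
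\end{Cor}

\begin{proof}
Its mapping cylinder is an $s$-cobordism with the DDP, and the collapse onto $X$ is an admissible retraction. Take this collapse as $r_0$ in the proof of the Main Theorem. Then $d(r,r_0)\leq3\sum_i\eps_i$, which can be made as small as we like.
\end{proof}

\end{document}
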